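\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\La}{\Lambda}
\newcommand{\ot}{\otimes}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}

\title{Products of zero-cycles and solvable curves in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a nonvanishing theorem for products of zero-cycles on powers of a very general abelian variety of large dimension. We deduce that such an abelian variety receives no nonconstant map from a curve obtained from the projective line by a bounded number of coverings, each of which is either of bounded degree, or abelian of arbitrary degree and ramification. It follows that for every $n$ and every complex function field $K$, some nonzero abelian variety over $K$ has only finitely many points over the maximal $n$-step solvable extension of $K$.
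\end{abstract}
\maketitle

\centerline{\sc Introduction}

\bigskip

This paper is about the zero-cycles and the curves on a very general abelian variety $A$. Polishchuk showed in \cite{P} that the Pontryagin products of such cycles span a Fourier-stable subring of $\CH^*(A)_\Q$, compatible with homomorphisms. To understand this subring one would like to know when a product of its generators vanishes, and which curves occur. We will see that an answer to the first question gives strong restrictions on the second.

Recall that Pirola proved in \cite{Pi} that a very general abelian variety of dimension at least $3$ contains no hyperelliptic curve. Voisin \cite{V2} proved that the least gonality of a curve in $A$ tends to infinity with $\dim A$, and Martin \cite{Ma} gave a linear bound. These results concern coverings of $\PP^1$ of bounded degree. Our main result allows unbounded degree. Start with $\PP^1$ and take $n$ successive branched coverings, each of which is either abelian or of degree at most $n$. We show that if $\dim A$ is large in terms of $n$ alone, then every map from the resulting curve to $A$ is constant (see Theorem \ref{tower-thm}). In particular, no curve in $A$ can be parametrized by radicals nested to depth $n$, however many radicals are used and whatever their exponents. Whether a given curve has a parametrization by radicals is a problem going back to Zariski \cite{Z} (see \cite{PS}). Here all curves in $A$ are treated at once.

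This has a consequence for Mordell--Weil groups. Frey and Jarden asked in \cite{FJ} whether every nonzero abelian variety over $\Q$ has infinite rank over $\Q^{\rm ab}$. We show that over complex function fields the analogous statement fails at every finite stage of the solvable closure. For each $n$ there is a nonzero abelian variety over $\C(t)$ with finitely many points over the maximal $n$-step solvable extension, and the same holds over $\Q(t_1,\ldots,t_N)$ for $N$ large in terms of $n$ (see Theorem \ref{MW-thm}). Abelian extensions with a fixed branch locus are studied in \cite{MW}; we put no condition on the ramification.

The proofs rest on a result about zero-cycles. Consider linear combinations of the cycles $([x_1]-[0])\times\cdots\times([x_k]-[0])$, which are Pontryagin products of $k$ zero-cycles on $A^k$. We prove that if two such combinations have nonzero infinitesimal invariants and $\dim A$ is large, then so does their product (see Theorem \ref{prod-thm} and Corollary \ref{prod-cor}). The essential point is that the bound on $\dim A$ does not depend on the number of points involved. The closest earlier result is Voisin's theorem \cite{V3} that a nontorsion class $D\in\operatorname{Pic}^0(A)$ has $D^2\ne0$ when $\dim A\ge4$.

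We borrow several ideas. The invariants are those of Mumford \cite{Mu} and Voisin \cite{V1}, written in Betti coordinates (cf.\ \cite{ACZ}). Specialization to products, with some factors kept fixed, comes from \cite{Pi} and \cite{V2}. Our descent through an abelian covering extends the observation, used in \cite{V3}, that the square of a class defined up to sign is well defined. We also use a finiteness theorem of Daw and Ren \cite{DR}.

\section{Products of zero-cycles}

Let $M=A_g(3)$ be the moduli space of complex principally polarized abelian varieties with level $3$ structure, and let $m=\dim M$. Let $\cA$ be the universal family and $V$ the Hodge bundle. We identify $T_M$ with $\Sym^2V^\vee$, the bundle of symmetric maps $V\to V^\vee$. Pull-backs of $\cA$ and $V$ are denoted by the same letters.

Let $\Phi:B\to M$ be a morphism from a smooth irreducible quasiprojective variety. For $t\in T_bB$ we set $\theta_t=d\Phi(t):V_b\to V_b^\vee$. Fix a finitely generated group $\La_0$ of sections of $\cA$ over $B$, and put $\La=\La_0\ot\C$. Complex conjugation of the scalars gives an involution $\xi\mapsto\bar\xi$ of the tensor algebra of $\La$.

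Locally $\cA=\C^g/(\tau\Z^g+\Z^g)$, and a section $x$ is given by a holomorphic function $z=\tau p+q$, with $p$ and $q$ real. Set
\begin{equation}\label{beta}
\beta_x=\tau\,dp+dq=dz-d\tau\cdot p .
\end{equation}
This is the derivative of $x$ for the flat structure on the bundle of real tori $\cA$. So it is a globally defined smooth $(1,0)$-form with values in $V^\vee$, additive in $x$, and \eqref{beta} holds in any flat real symplectic frame. We define a pairing $\delta$ between $\bigoplus_k\La^{\ot k}$ and the algebra $\bigoplus_k\bigwedge^kT_bB\ot V_b^{\ot k}$. It is zero on different degrees, and
\begin{equation}\label{delta}
\delta(x_1\ot\cdots\ot x_k)(t_1\wedge\cdots\wedge t_k\ot\omega_1\ot\cdots\ot\omega_k)
=\det\bigl(\langle\omega_i,\beta_{x_i}(t_j)\rangle\bigr).
\end{equation}
We call the argument in \eqref{delta} {\it admissible} if $\theta_{t_j}\omega_i=0$ for all $i,j$. In that case $\beta_{x_i}$ can be replaced by $dz_i$. Hence $\delta(\xi)$ is holomorphic on holomorphic families of admissible arguments.

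Now assume that $\Phi$ is smooth. The admissible arguments then span a graded holomorphic bundle $\cG$ on $B$. Let $F$ be either $T_B$ or an algebraic subbundle of $\ker d\Phi$, and let $\cG^F\subset\cG$ be spanned by the admissible arguments with $t_1\in F$. We say that a tensor $\xi$ is {\it null} if $\delta(\xi)$ vanishes identically on $\cG$. By Laplace expansion, the null tensors form a graded two-sided ideal.

The meaning of these definitions, which is not needed in the proofs, is as follows. The component of $[x]$ in Beauville's summand $\CH^g_1$ is additive in $x$ (see \cite{B}). Thus $\xi\in\La^{\ot k}$ defines a family of zero-cycles on the varieties $\cA_b^k$. The restriction of $\delta(\xi)$ to $\cG$ is its infinitesimal invariant, and if $\xi$ is not null then the cycle is nonzero in $\CH_0(\cA_b^k)\ot\C$ for very general $b$ (see \cite{Mu}, \cite{V1}).

\begin{thm}\label{prod-thm}
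Let $k,l,r$ be positive integers. Put $c=r^22^k3^l$ and $d=2c+5l$, and assume that $g\ge(l+2)d$. Let $E\subset\bigoplus_{i=1}^k\La^{\ot i}$ be a graded subspace of dimension $\le r$, and let $\zeta\in\La^{\ot l}$ be such that $\bar\zeta$ is not null. Then for all $b$ in a dense subset of $B$ (in the classical topology) there exist a graded subspace $S\subset\cG^F_b$ and an element $\kappa\in\cG_b$ of degree $l$ with the following properties:

\noindent
(a) $\delta(\zeta)(\kappa)\ne0$;

\noindent
(b) $S$ maps isomorphically onto the image of $\cG^F_b\to E^*$;

\noindent
(c) $S\cdot\kappa\subset\cG_b^F$, and for all $\xi\in E$, $\zeta'\in\La^{\ot l}$ and $\alpha\in S$ one has
$$\delta(\xi\ot\zeta')(\alpha\cdot\kappa)=\delta(\xi)(\alpha)\,\delta(\zeta')(\kappa).$$
\end{thm}

\begin{cor}\label{prod-cor}
Let $g$ be large in terms of $k$ and $l$, and let $\xi\in\La^{\ot k}$, $\zeta\in\La^{\ot l}$. Then $\zeta$ is null if and only if $\bar\zeta$ is null. If $\delta(\xi)$ is nonzero on $\cG^F$ and $\zeta$ is not null, then $\delta(\xi\ot\zeta)$ is nonzero on $\cG^F$.
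\end{cor}

\begin{proof}
The first assertion follows from (a). For the second, take $E=\C\xi$.
\end{proof}

The proof of the theorem takes place on a complete subvariety along which $\cA$ splits. Let $g=g_1+\cdots+g_s$ and $\gamma\in\Sp_{2g}(\Q)$. For sufficiently divisible $N$, the map $(\tau_1,\ldots,\tau_s)\mapsto\gamma\cdot\operatorname{diag}(\tau_1,\ldots,\tau_s)$ induces a finite morphism
$$\iota:P=\textstyle\prod_iA_{g_i}(N)\to M,$$
which we call a {\it product locus}. On $P$ we have an orthogonal decomposition $V=\bigoplus V_i$, and $T_P=\bigoplus\Sym^2V_i^\vee$.

\begin{lem}\label{avoid-lem}
Let $\Sigma\subset M$ be a closed subset of codimension $>l$, and suppose that all $g_i>4l$. Then there is a proper closed subset $\Xi\subset M$ such that $\iota^{-1}(\Sigma)$ has codimension $>l$ in $P$ whenever $\iota(P)\not\subset\Xi$.
\end{lem}

\begin{proof}
We may assume that $\Sigma$ is irreducible. For an irreducible subvariety $Z\subset M$, let $\langle Z\rangle$ be the smallest weakly special subvariety containing it. The {\it defect} of $Z$ is $\dim\langle Z\rangle-\dim Z$. One calls $Z\subset\Sigma$ {\it weakly optimal} if every larger irreducible subvariety of $\Sigma$ has larger defect. We use the following result (\cite[Prop.\ 6.3]{DR}, which is unconditional by \cite{MPT}). There are finitely many special subvarieties of $M$, each with a splitting $X_1\times X_2$ of its symmetric domain, such that for every weakly optimal $Z\subset\Sigma$ the variety $\langle Z\rangle$ is the image of $X_1\times\{x_2\}$ for one of them. Let $\Xi$ be the union of those that are different from $M$.

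Suppose that $\iota^{-1}(\Sigma)$ has a component $Z$ of codimension $\le l$. Then $\iota(Z)$ has defect $\le l$, so it lies in a weakly optimal $Z'\subset\Sigma$ of defect $\le l$. The variety $\langle Z'\rangle$ is not a point. It is not $M$ either, because $\Sigma$ has codimension $>l$. Since the Siegel space is irreducible, we get $Z'\subset\Xi$. If $\iota(P)\not\subset\Xi$, it follows that $Z$ lies in a proper special subvariety of $P$.

It remains to see that such a subvariety has codimension $>l$. It comes from a proper semisimple subgroup $H$ of $G=\prod\Sp_{2g_i}$. Some factor of $G$ acts almost faithfully on $G/H$, and its maximal torus has an orbit of dimension $g_i$. Hence $\dim G/H\ge\min g_i$. The symmetric space of $H$ has real dimension at most $(\dim H+\operatorname{rk}H)/2$, and for the split group $G$ equality holds. So the complex codimension is at least $\min g_i/4>l$.
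\end{proof}

The next lemma is the main step. It turns nonvanishing along a complete variety into nonvanishing in transverse directions, and these directions can be chosen very freely. Here $\Phi$ need not be smooth.

\begin{lem}\label{boundary-lem}
Let $Y\to B$ be a morphism from a smooth connected projective variety. Assume that $Y\to M$ factors through a product locus, and that its projections to the factors numbered $1,\ldots,l$ are constant, so that $V_1,\ldots,V_l$ are trivial on $Y$. For $1\le i\le l$, let $T_i\to T_B|_Y$ be a map of vector bundles such that $\theta(T_i)\subset\Sym^2V_i^\vee$ and the map
$$T_i\ot V_i\to V_i^\vee,\qquad t\ot\omega\mapsto\theta_t\omega,$$
is surjective at every point of $Y$. Let $N_i$ be its kernel.

Let $\zeta\in\La^{\ot l}$. Suppose that for some $\omega_i\in V_i$ the holomorphic $l$-form $\delta(\bar\zeta)(\,\cdot\ot\omega_1\ot\cdots\ot\omega_l)$ on $Y$ is nonzero. Then
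$$s(\zeta):\ \kappa_1\ot\cdots\ot\kappa_l\mapsto\delta(\zeta)(\kappa_1\cdots\kappa_l)$$
is a nonzero holomorphic section of $N_1^\vee\ot\cdots\ot N_l^\vee$.
\end{lem}

\begin{proof}
We have exact sequences of vector bundles
\begin{equation}\label{seq}
0\to V_i\to T_i^\vee\ot V_i^\vee\to N_i^\vee\to0.
\end{equation}
Cup product with their extension classes gives a map
$$\partial:H^0\bigl(Y,\textstyle\bigotimes_iN_i^\vee\bigr)\to H^l(Y,\mathcal O)\ot\bigotimes_iV_i.$$
It kills every section that lifts holomorphically to $T_i^\vee\ot V_i^\vee$ in one of the factors.

For a section $x$, let $\beta_x^{ij}$ be the $V_i^\vee$-component of $\beta_x$ restricted to $T_j$. We compute it in a frame adapted to the product locus. For $j\ne i$, formula \eqref{beta} gives $\beta^{ij}_x(t)=dz_i(t)$, where now $z_i$ is the $i$th block of $z$. So $\beta_x^{ij}$ is holomorphic. For $j=i$ it gives $\beta_x^{ii}(t)=dz_i(t)-\theta_tp_i$. Along $Y$ the matrix $\tau$ is block diagonal and $\tau_i$ is constant, so
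$$p_i=(\operatorname{Im}\tau_i)^{-1}\operatorname{Im}z_i,\qquad
\bar\partial p_i=\tfrac{\sqrt{-1}}2(\operatorname{Im}\tau_i)^{-1}\,d\bar z_i .$$
Thus $\beta_x^{ii}$ induces a holomorphic section of $N_i^\vee$. Its coboundary for \eqref{seq} is the class of $d\bar z_i$, up to a constant invertible matrix that does not depend on $x$.

Expanding the determinant \eqref{delta}, we obtain
$$s(x_1\ot\cdots\ot x_l)=\sum_{\sigma\in S_l}\operatorname{sgn}(\sigma)\,\beta_{x_1}^{1\sigma(1)}\cdots\beta_{x_l}^{l\sigma(l)}.$$
Each term is a holomorphic section of $\bigotimes N_i^\vee$. A term with $\sigma\ne1$ lifts holomorphically in every factor moved by $\sigma$, so $\partial$ kills it. The term with $\sigma=1$ is sent, up to sign, to the product of the $l$ coboundaries. Hence, up to the constant matrices above, $\partial s(\zeta)$ is the class of the complex conjugate of the vector-valued holomorphic $l$-form $\delta(\bar\zeta)|_Y$. A nonzero antiholomorphic form on $Y$ has nonzero Dolbeault class. Therefore $s(\zeta)\ne0$.
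\end{proof}

\begin{proof}[Proof of Theorem \ref{prod-thm}]
Extend $\Phi$ to a projective morphism $\bar B\to M$, with $\bar B$ smooth, such that the sections in $\La_0$ extend to $\bar B$. Let $\Sigma\subset M$ be the image of the locus in $\bar B$ where $d\Phi$ has rank $<m-l$. It is closed, of codimension $>l$. We will use product loci with factors numbered $0,1,\ldots,l,*$, the first $l+1$ of which have dimension $d$. Let $\Xi$ be given by Lemma \ref{avoid-lem}.

Fix a nonempty open set $\Omega\subset B$; we have to find a suitable point in $\Omega$. After shrinking $\Omega$, we may assume that $\cG^F\to E^*$ has constant rank there and that $\delta(\bar\zeta)$ is nonzero on each fibre of $\cG$.

\medskip
\noindent{\it Step 1. The choice of a splitting.}
At a point $b\in\Omega$, choose admissible arguments $\alpha_1,\ldots,\alpha_{r'}$, with first vector in $F$, whose images form a basis of the image of $\cG_b^F\to E^*$. Choose also an admissible $\alpha_0$ with $\delta(\bar\zeta)(\alpha_0)\ne0$. The symmetric maps killing a given subspace are spanned by those of rank one. So we may assume that $\theta_t$ has rank $\le1$ for every vector $t$ in these arguments. Perturbing the forms in $\alpha_0$ inside the common kernel of its maps $\theta_t$, we may assume that they are linearly independent. Since $d\ge2rk$ and $d\ge l$, each of the following conditions is then satisfied by some decomposition $V_b=V_0\oplus\cdots\oplus V_l\oplus V_*$ with the prescribed dimensions:

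\noindent
(i) the forms in $\alpha_1,\ldots,\alpha_{r'}$ lie in $V_*$, and their vectors $t$ have $\theta_t\in\Sym^2V_*^\vee$;

\noindent
(ii) the $i$th form in $\alpha_0$ lies in $V_i$, and its vectors $t$ have $\theta_t\in\Sym^2V_0^\vee$.

A splitting $T_bB=T_M\oplus\ker d\Phi$ lets $\GL(V_b)$ act on admissible arguments, preserving $\cG_b^F$. The nonvanishing conditions imposed on the $\alpha_j$ are Zariski open, and the unitary group is Zariski dense in $\GL(V_b)$. Hence, after changing the $\alpha_j$, we can satisfy (i) and (ii) with one orthogonal decomposition.

The group $\Sp_{2g}(\R)$ is transitive on points of the Siegel space equipped with such a decomposition, $\Sp_{2g}(\Q)$ is dense in it, and $\Phi$ is a submersion on $\Omega$. Moving $b$ and the $\alpha_j$ slightly, we can therefore assume that the decomposition comes from a point $p$ of a product locus $P$ with $\iota(P)\not\subset\Xi$. Moving them again, we can assume that $p$ is a general point of $P$.

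\medskip
\noindent{\it Step 2. The choice of $Y$.}
Let $P_0\simeq A_d(N)$ be the subvariety of $P$ through $p$ along which only the factor $0$ varies. It meets $\iota^{-1}(\Sigma)$ in codimension $>l$, and $p$ is not in this intersection. The Satake boundary of $P_0$ has codimension $d>l$. Cutting by general hypersurfaces of large degree through $p$, with prescribed tangent spaces, we find a complete $l$-dimensional subvariety $Y_0\subset P_0$ which avoids $\iota^{-1}(\Sigma)$, is smooth at $p$, and is tangent to the images of the vectors of $\alpha_0$.

The projective variety $Y_0\times_M\bar B$ is smooth at $(p,b)$. Choose in it an irreducible $l$-dimensional subvariety which is smooth at this point and tangent to the vectors of $\alpha_0$, and let $Y$ be its resolution. Then $\delta(\bar\zeta)$ gives a nonzero $l$-form on $Y$, as in Lemma \ref{boundary-lem}. Moreover, $d\Phi$ has rank $\ge m-l$ at every point of the image of $Y$.

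Extend $\alpha_1,\ldots,\alpha_{r'}$ to rational families of admissible arguments on $Y$, regular at $b$. Namely, keep the forms constant in the trivial bundle $V_*$, and extend each vector to a rational section $u$ of $T_{\bar B}|_Y$ with $\theta_u$ constant, the first vector staying in $F$.

\medskip
\noindent{\it Step 3. The choice of the bundles $T_j$.}
We construct $T_1,\ldots,T_l$ successively, blowing up $Y$ when necessary. They will have rank $2$, satisfy the assumptions of Lemma \ref{boundary-lem}, and have the following further property. Let $u_1\wedge\cdots\wedge u_a\ot\eta$ be one of $\alpha_1,\ldots,\alpha_{r'}$, and let $\xi\in E$ have degree $a$. Then at the generic point of $Y$
\begin{equation}\label{mixed}
\delta(\xi)\Bigl(\bigwedge_{i\in I}u_i\wedge\bigwedge_{j\in J}t_j\ot\eta\Bigr)=0
\quad\text{whenever } J\ne\emptyset,\ |I|+|J|=a,\ t_j\in T_j .
\end{equation}

Suppose that $T_1,\ldots,T_{j-1}$ have been chosen. Consider the vectors $t_j$ with $\theta_{t_j}\in\Sym^2V_j^\vee$. On these vectors, the equations \eqref{mixed} with $\max J=j$ amount to at most $c$ linear conditions. The conditions are meromorphic on $Y$, since the arguments in \eqref{mixed} are admissible. After a blow-up, the generic space of solutions extends to a subbundle $T_j'\subset T_{\bar B}|_Y$ of corank at most $m-\binom{d+1}2+c$.

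At every point of $Y$, the space $\theta(T'_j)$ lies in $\Sym^2V_j^\vee$. It has codimension at most $c+l$ there, because $d\Phi$ has rank $\ge m-l$. So for every nonzero $\omega\in V_j$, the map $t\mapsto\theta_t\omega$ has rank at least $d-c-l$ on every fibre of $T_j'$. Choose a line bundle $L$ such that $T_j'\ot L$ is globally generated. We have
$$2(d-c-l)>l+d-1=\dim\bigl(Y\times\PP(V_j)\bigr).$$
Hence there is no point of $Y$ at which two general sections of $T_j'\ot L$ kill a common nonzero vector of $V_j$. These sections define $T_j=L^{-1}\oplus L^{-1}\to T_j'$. Since the maps $\theta_t$ are symmetric, $T_j\ot V_j\to V_j^\vee$ is everywhere surjective. Later blow-ups preserve all these properties.

\medskip
\noindent{\it Step 4. Conclusion.}
Apply Lemma \ref{boundary-lem} to $Y\to\bar B$. At a general point of $Y$, whose image we can take to be in $\Omega$ and close to $b$, there are $\kappa_i\in N_i$ such that $\kappa=\kappa_1\cdots\kappa_l$ satisfies (a). Let $S$ be spanned by the values of $\alpha_1,\ldots,\alpha_{r'}$ at this point. Then (b) holds.

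The kernel of $\Sym^2V_i^\vee\ot V_i\to V_i^\vee$ is an irreducible $\GL(V_i)$-module, so it is spanned by its decomposable elements. As $d\Phi$ is surjective at our point, the image of $\kappa_i$ in $T_B\ot V$ is a sum of tensors $t\ot\omega$ with $\theta_t\in\Sym^2V_i^\vee$, $\omega\in V_i$ and $\theta_t\omega=0$. Therefore $\kappa\in\cG$ and $S\cdot\kappa\subset\cG^F$. Finally, in the Laplace expansion of $\delta(\xi\ot\zeta')(\alpha_j\cdot\kappa)$, all terms except $\delta(\xi)(\alpha_j)\,\delta(\zeta')(\kappa)$ vanish by \eqref{mixed}. This proves (c).
\end{proof}

\section{Solvable curves and solvable points}

By an {\it $n$-tower} over a field $K$ we mean a chain of finite extensions $K=K_0\subset K_1\subset\cdots\subset K_n$ in which each step is either abelian or of degree at most $n$. We call a principally polarized abelian variety in characteristic zero {\it very general} if its moduli point lies in no proper subvariety of $A_g$ defined over $\bar\Q$.

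\begin{thm}\label{tower-thm}
For every $n$ there is a number $g(n)$ with the following property. Let $A$ be a very general principally polarized abelian variety of dimension $g\ge g(n)$ over an algebraically closed field $k$ of characteristic zero. Let $X$ be a smooth projective curve whose function field is contained in an $n$-tower over $k(t)$. Then every morphism $X\to A$ is constant.
\end{thm}

Note that the conclusion is invariant under isogeny, so it holds for any type of polarization.

\begin{proof}
We may assume that $n\ge2$. Choose $g(n)$ so that Theorem \ref{prod-thm} applies with all three parameters at most $n^n$. Suppose that there is a nonconstant morphism. Replace $X$ by the Galois closure of the tower, with group $G$. We obtain subgroups $G=G_0\supset\cdots\supset G_n$ and a nonconstant $G_n$-invariant morphism $X\to A$. Each $G_{i+1}$ either is normal in $G_i$ with abelian quotient, or has index at most $n$ in $G_i$.

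Spread these data out over a variety defined over $\bar\Q$, and extend scalars to $\C$. Since $A$ is very general, we get a smooth irreducible variety $U$ with a smooth morphism to $M$. Over $U$ we have a smooth projective family of connected curves $B\to U$, with an action of $G$ whose quotient is $\PP^1\times U$. We also have a $G_n$-invariant section $x$ of $\cA$ over $B$ which is nonconstant on the fibres. Let $\La_0$ be generated by the conjugates of $x$, and let $F=T_{B/U}$. The action of $G$ on tensors commutes with complex conjugation, and $\delta$ is $G$-equivariant.

Call a homogeneous tensor $\xi$ {\it moving} if $\delta(\xi)$ is not identically zero on $\cG^F$. Clearly $x$ is moving.

We claim that a $G$-invariant tensor $\xi$, say of degree $a$, is never moving. Indeed, fix $u\in U$, forms $\omega_1,\ldots,\omega_a\in V_u$, and vectors $t_2,\ldots,t_a\in T_uU$ whose images in $T_M$ kill these forms. Let $\tilde t_j$ be local lifts of the $t_j$ to $B$. The expression
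$$v\mapsto\delta(\xi)(v\wedge\tilde t_2\wedge\cdots\wedge\tilde t_a\ot\omega_1\ot\cdots\ot\omega_a),\qquad v\in F,$$
does not depend on the lifts, because $F$ has rank one. So it is a holomorphic $1$-form on the complete curve $B_u$. This form is $G$-invariant, and $B_u/G=\PP^1$, so it vanishes.

It now suffices to show that a moving $G_{i+1}$-invariant tensor $\xi$ of degree $a\le n^{n-1}$ gives rise to a moving $G_i$-invariant tensor of degree at most $na$.

\medskip
\noindent{\it The abelian case.}
Decompose $\xi$ into eigenvectors for $G_i/G_{i+1}$. One of them, say $\xi_\chi$, is moving. Then $\xi_\chi\ot\overline{\xi_\chi}$ is $G_i$-invariant, and it is moving by Corollary \ref{prod-cor}.

\medskip
\noindent{\it The case of index at most $n$.}
Let $\xi_\sigma$, for $\sigma\in G_i/G_{i+1}$, be the conjugates of $\xi$. We will show that one of the invariant tensors $\sum_\sigma\xi_\sigma^{\ot j}$, $1\le j\le n$, is moving. Put $\eta_0=\xi$, and let $\eta_1,\ldots,\eta_q$, where $q<n$, be the conjugates whose difference with $\xi$ is not null. Consider the following linear forms on $\cG^F$:
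$$v_e^{(s)}=\sum_{j=1}^{s+1}\delta(\eta_e^{\ot j}),\qquad 0\le e,s\le q .$$
Let $\Omega\subset B$ be the dense open set on which every collection of these forms has its maximal rank. We prove by induction on $s$ that, at the points of $\Omega$,
\begin{equation}\label{span}
v_0^{(s)}\notin\operatorname{span}\bigl(v_1^{(s)},\ldots,v_s^{(s)}\bigr).
\end{equation}
It is enough to check this at one point of $\Omega$. For $s=0$ it says that $\xi$ is moving.

Assume \eqref{span} for some $s<q$. Let $E$ be spanned by the tensors $\eta_e^{\ot j}$ with $1\le j\le s+1$, and let $\zeta=\eta_0-\eta_{s+1}$. By Corollary \ref{prod-cor}, $\bar\zeta$ is not null. So Theorem \ref{prod-thm} provides $S$ and $\kappa$ at some point of $\Omega$. By (b) and \eqref{span}, there is $\alpha\in S$ such that $v_0^{(s)}(\alpha)\ne0$ and $v_e^{(s)}(\alpha)=0$ for $1\le e\le s$. By (b), the components of $\alpha$ have degrees among $a,2a,\ldots,(s+1)a$. Put
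$$\alpha'=\alpha\cdot\kappa-\delta(\eta_{s+1})(\kappa)\,\alpha\in\cG^F .$$
By (c),
$$v_e^{(s+1)}(\alpha')=v_e^{(s)}(\alpha)\cdot\delta(\eta_e-\eta_{s+1})(\kappa).$$
This vanishes for $1\le e\le s+1$, and by (a) it does not vanish for $e=0$. The induction is complete.

Since the null tensors form an ideal, a conjugate that differs from $\xi$ by a null tensor has the same powers as $\xi$ on $\cG^F$. Hence
$$\sum_{j=1}^{q+1}\delta\Bigl(\sum_\sigma\xi_\sigma^{\ot j}\Bigr)=\mu\,v_0^{(q)}+v_1^{(q)}+\cdots+v_q^{(q)}$$
for some integer $\mu\ge1$. By \eqref{span} this is nonzero, as required.
\end{proof}

For a field $K$, put $K^{(0)}=K$, and let $K^{(n+1)}$ be the maximal abelian extension of $K^{(n)}$.

\begin{thm}\label{MW-thm}
Let $K$ be the function field of a geometrically integral curve over a field $k$ of characteristic zero, and suppose that $K$ has degree $e$ over a subfield $k(t)$. If the transcendence degree of $k$ over $\Q$ is large enough in terms of $n$ and $e$, then there is a nonzero abelian variety $A'$ over $K$ such that $A'(K^{(n)})$ is finite.

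In particular, for every $n$ such an abelian variety exists over every finitely generated transcendental extension of $\C$, and over $\Q(t_1,\ldots,t_N)$ for all sufficiently large $N$.
\end{thm}

\begin{proof}
Put $n'=\max(n+1,5e)$. By the assumption on $k$, there is a very general principally polarized abelian variety of dimension $g(n')$ over a finite extension of $k$. Let $A$ be its Weil restriction to $k$. Over $\bar k$, the variety $A$ is a product of very general abelian varieties of that dimension.

The polynomial $y^5-y$ defines a covering of $\PP^1$ whose local monodromies are four transpositions and a $5$-cycle. After a fractional linear change of $t$, we may assume that $K/k(t)$ is unramified over these five branch points. Then $y^5-y-t$ has Galois group $S_5$ over $\bar kK$. The extension $K'=\bar kK^{(n)}$ of $\bar kK$ is solvable, so the Galois group over $K'$ contains $A_5$, and the polynomial remains irreducible over $K'$.

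Let $L=K(y)$, and let $A'$ be the identity component of the kernel of the norm map $\operatorname{Res}_{L/K}(A_L)\to A_K$. It has dimension $4\dim A$. A $K'$-point of $A'$ is a point of $A$ over the field $LK'$ whose norm to $K'$ is zero. Such a point is defined over an $n'$-tower over $\bar k(t)$: first pass to $\bar kL$, and then take $n$ abelian steps. By Theorem \ref{tower-thm} it lies in $A(\bar k)$, and on $A(\bar k)$ the norm is multiplication by $5$. Hence $A'(K^{(n)})\subset A'(K')\subset A[5]$.
\end{proof}

\medskip
\noindent{\bf Remarks.}
1. Over a large field in the sense of Pop \cite{Pop}, the rational points of a smooth irreducible variety are Zariski dense as soon as there is one. So the fields $K^{(n)}$ in Theorem \ref{MW-thm} are not large. In particular, none of the fields $\C(t)^{(n)}$ is pseudo algebraically closed.

\noindent
2. The number $g(n)$ is effective, but it grows rapidly, because each abelian step doubles the degree of the tensor. For this reason the method does not treat the full solvable closure, and Zariski's question for radicals of unbounded depth remains open. It also says nothing about the original question of Frey and Jarden, since it requires transcendental moduli.

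\end{document}
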